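\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dead}{\mathrm{dead}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Prop}{\mathsf{P}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{The Update Time of Succinct Dictionaries Is Inverse-Ackermann}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic dictionary supports insertions, deletions and membership queries on a set of at most $n$ keys from $[U]$. It wastes $r$ bits per key if it occupies $\log\binom Un+rn$ bits. For $U=n^{1+\Theta(1)}$, Li, Liang, Yu and Zhou proved that with $O(\log^{(k)}n)$ wasted bits per key, updates \emph{or} queries need $\Omega(k)$ cell-probes. They left open what can be said about updates alone.

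We resolve this problem and determine the whole trade-off for $r\ge1$. With $O(r)$ wasted bits per key and expected query time $O(q)$, the optimal expected amortized update time in the cell-probe model is
\[
  \Theta\bigl(\alpha(n,r)+\max\{0,\ \log^*n-\log^*(r+q)\}\bigr),
\]
where $\alpha(n,r)$ is a two-parameter inverse Ackermann function. Thus $O(1)$ wasted bits per key force update time $\Omega(\alpha(n))$ however slow the queries are, and this is attained with query time $O(\log\log n)$. In particular, the known $\Omega(\log^*n)$ bound does not extend to updates alone.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{dictionary} represents a set of at most $n$ keys from $[U]$. An update inserts a key that is absent or deletes a key that is present, and a query asks whether a key is present. If the dictionary occupies $\log\binom Un+rn$ bits, it has $r$ \emph{wasted bits per key}. Throughout, $U=n^{1+\Theta(1)}$, and time is measured in probes to memory cells of $w=\Theta(\log U)$ bits.

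Improving on a long line of constructions (e.g.,~\cite{RR03,ANS10}), Bender, Farach-Colton, Kuszmaul, Kuszmaul and Liu~\cite{BFK22} obtained $O(\log^{(k)}n)$ wasted bits per key, update time $O(k)$ and query time $O(1)$, for every $k\le\log^*n$. Here $\log^{(k)}$ is the $k$-fold logarithm. The main theorem of Li, Liang, Yu and Zhou~\cite{LLYZ23} states that in this much space, the slowest of the three operations takes time $\Omega(k)$.

That theorem does not say which operation is slow. When keys carry long values, the same paper shows that it must be the updates. For keys alone, it leaves open the problem of proving any lower bound without a constraint on the query time. The difficulty is that a deletion tells the dictionary everything that it must forget. A key can therefore be XORed into several cells and later XORed out, without ever being read.

In this paper, we find the answer in the Ackermann hierarchy. Let $F_1(x)=2x$, and for $k\ge2$ let $F_k(0)=1$ and $F_k(x+1)=F_{k-1}(F_k(x))$. Put
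\[
 \alpha_k(n)=\min\{x:F_k(x)\ge n\},\qquad
 \alpha(n,r)=\min\{k\ge1:\alpha_k(n)\le r+2\},\qquad \alpha(n)=\alpha(n,1).
\]
So $\alpha_2(n)=\lceil\log n\rceil$ and $\alpha_3(n)=\log^*n$.

Our dictionaries have a memory of fixed size and always answer correctly. They may use private coins and a free read-only random string. The \emph{update time} is at most $t_u$ if every fixed sequence of $m\ge n$ updates, starting from the empty set, makes at most $t_um$ probes in expectation. The \emph{query time} is at most $q$ if after every fixed sequence of updates, every fixed query makes at most $q$ probes in expectation.

\begin{theorem}\label{thm:main}
For all integers $r,q\ge1$, the optimal update time of a dictionary with $O(r)$ wasted bits per key and query time $O(q)$ is
\[
  \Theta\bigl(\alpha(n,r)+\max\{0,\ \log^*n-\log^*(r+q)\}\bigr).
\]
\end{theorem}

The first term is a lower bound that holds with no assumption on the queries.

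\begin{theorem}\label{thm:lb}
Every dictionary with $O(r)$ wasted bits per key has update time $\Omega(\alpha(n,r))$, regardless of its query time. In particular, for $k\le\alpha(n)$, a dictionary with $O(\alpha_k(n))$ wasted bits per key has update time $\Omega(k)$.
\end{theorem}

The second term strengthens the main theorem of~\cite{LLYZ23}, which follows by taking $q\le k$.

\begin{theorem}\label{thm:slow}
Every dictionary with $O(r)$ wasted bits per key and query time $q$ has update time $\Omega(\log^*n-\log^*(r+q))$. In particular, for $k\le\log^*n$, if the wasted bits per key and the query time are both $O(\log^{(k)}n)$, then the update time is $\Omega(k)$.
\end{theorem}

A new data structure shows that these are the only two obstacles.

\begin{theorem}\label{thm:ub}
Let $r,q\ge1$ be integers and $d=\max\{1,\log^*n-\log^*q\}$. There is a dictionary with $O(r)$ wasted bits per key, update time $O(\alpha(n,r)+d)$ and query time $O(q+d)$.
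\end{theorem}

For example, allow query time $O(\log\log n)$. Then $O(1)$ wasted bits per key are compatible with update time $O(\alpha(n))$, and $O(\log^*n)$ wasted bits per key with constant update time. With long values, both settings require update time $\Omega(\log^*n)$~\cite{LLYZ23}.

Theorem~\ref{thm:main} follows from these three results. For its upper bound, use Theorem~\ref{thm:ub} when $q\ge\max\{r,\log^*n\}$. In the remaining cases the claimed bound is $\Omega(1+\max\{0,\log^*n-\log^*r\})$, and the dictionary of~\cite{BFK22} attains it.

\medskip
Work since~\cite{LLYZ23} has gone in other directions. Its authors gave upper bounds for $r=o(1)$~\cite{LLYZ24}. Domingues~\cite{Dom26} and D'Ambrosio~\cite{DA26} extended the lower bounds to large universes, and the latter also repaired a conditioning step in the original proof. These extensions still charge for queries. Compression with local updates has also been studied in information theory~\cite{VT19}.

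We take several ideas from earlier work. Charging repeated probes to time scales is the information transfer method~\cite{PD06}. From~\cite{LLYZ23} we take the random replacement sequence and the observation that a succinct memory cannot remember the order of many updates. Our proof of Theorem~\ref{thm:slow} is a variant of their outer and inner games, though we use none of their lemmas. Theorem~\ref{thm:lb} needs a different argument. Our data structure superimposes keys as invertible Bloom lookup tables do~\cite{GM11}, and its outer layer follows the recursive bucketing of~\cite{BFK22,LLYZ24}. Nested scales leading to $\alpha_k$ are familiar from range sums~\cite{Yao82}, superconcentrators~\cite{DDPW83} and encoding circuits~\cite{GHK13}.

\section{Technical Overview}\label{sec:overview}

This section is only intuition. Think of $n$ cells, each holding the XOR of about $t$ keys. A cell whose keys are all deleted becomes a \emph{hole}, and a succinct dictionary must fill holes almost at once. Filling them with newly inserted keys records which insertion followed which deletion. Erasing this record is what costs $\log^*n$ in~\cite{LLYZ23}.

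\paragraph{The upper bound.}
A cell gives warning before it becomes a hole, since it loses its keys one at a time. We then XOR into it a few keys from a small set of \emph{references}. If the cell later empties, it gives a redundant equation on the references. This redundancy is spread over many cells, so a new key has many places to go and needs only a short pointer. References must be decoded before they can be added to a cell, and a smaller set can be decoded more often. A threatened cell thus starts with a tiny set and moves to larger ones as time passes. Each additional warning lowers the number of moves by one level of the Ackermann hierarchy.

\paragraph{The lower bound.}
We show that any dictionary with update time $t$ has many \emph{threads}: sets of cells that become compressible once $j=O(t)$ particular keys are known. We wait until some threads lose a key. By averaging, there is a long range of time scales in which their cells are rarely probed again. Below this range, insertions cannot repair them, since the memory would then remember the order of the updates. We are left with fewer threads, each depending on $j-1$ keys. Threads that depend on no key contradict the space bound. The scales for all later steps must fit inside the range found in the current step, which produces the Ackermann recursion.

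A general dictionary may mix all the cells that a batch of updates probes. To follow a thread through a batch, we need to assign these cells to individual keys. We obtain such an assignment from a dictatorship test.

\section{Hard Distribution and Proof of the Update-Only Bound}\label{sec:hard}

Fix a dictionary with $N$ cells and update time $t_u$. Scaling $r$ by a constant changes our bounds by $O(1)$, so assume $Nw\le\log\binom Un+rn$. Every update changes the memory, so $t_u\ge1$. Both lower bounds are trivial unless $n$ is large, $r\le\log\log n$ and $t_u\le\log^*n$, and we assume this. Then $N=\Theta(n)$.

Writing $F^{(i)}$ for the $i$-fold iterate, the definition of $F_k$ gives, for $x\ge3$,
\begin{equation}\label{eq:ack}
 F_k^{(i)}(x)\le F_{k+1}(x+i),\qquad F_k(x+1)\le F_k(2^{x-1})\le F_{k+1}(x).
\end{equation}

\subsection{The Distribution}

Let $b=\lfloor\log(U/2n)\rfloor=\Theta(w)$. We use keys that consist of a \emph{name} in $[2n]$ and a \emph{value} in $\{0,1\}^b$. The value is part of the key, so a deletion supplies it. Put $T=\lceil40t_u\rceil$ and $m_0=\lfloor\min\{n,N\}/(16T)\rfloor$.

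\begin{quote}
Insert the names $1,\dots,n$ with independent uniform values. Then run $\lceil n/(2m_0)\rceil$ \emph{phases}. At the start of a phase, call the $n$ present names \emph{old} and the others \emph{new}. Give the new names fresh uniform values, and order the old names and the new names independently at random. For $i=1,\dots,2m_0$, \emph{step} $i$ deletes the $i$-th old key and inserts the $i$-th new key.
\end{quote}

There are at most $5n$ updates, so a random phase makes at most $Tm_0/4$ probes in expectation. Fixing all coins makes the dictionary deterministic, though it may depend on the position of an update in the sequence. Let $K$ denote prefix Kolmogorov complexity given this deterministic dictionary. By Markov's inequality and counting, we can fix the coins, a phase, the history before it, and its values $v=(v_1,\dots,v_{2n})$, so that:
\begin{itemize}[itemsep=0pt]
\item $K(v)\ge2nb-n$;
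\item the phase makes at most $Tm_0$ probes in expectation;
\item if the query time is $q$, then querying a random present old key before a random step of the phase takes at most $4q$ probes in expectation.
\end{itemize}
Let $O$ be the set of old names of this phase. Run a uniformly random number of steps in $[0,m_0)$, and call that moment \emph{time $0$}. Each of the next $m_0$ steps makes at most $T$ probes in expectation. Before each of them, querying a random present old key takes at most $8q$ probes in expectation.

The \emph{past} at time $s$ consists of the offset and the updates so far. Given the past, the remaining old and new names are in uniformly random order. At least $n/2$ old names are always present. We write $M_s$ for the memory at time $s$, and $\dead(s)$ for the set of old names deleted by then.

Let $x_0=c_1(T+r)$ for a sufficiently large integer constant $c_1$; in particular $m_0\ge2n/x_0$. Let $\bar n$ be the largest power of two not exceeding $n$. A \emph{scale} is a power of two $y\in[x_0,\log\log n]$, and an interval \emph{of scale $y$} consists of $\bar n/y$ consecutive steps.

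\subsection{Measuring Information}

For a set $C$ of cells and a set $X$ of names, $M[C]$ and $v_X$ are the corresponding subtuples, together with their index sets. We call a quantity \emph{negligible} if it is at most $n(\log\log n)^{O(1)}$, and write $\lesssim$ for inequality up to a negligible term. Any set of cells or names has a description of $O(n)$ bits, so such sets are essentially free. All our parameters, their reciprocals, and the number of inequalities that we add up will be at most $(\log\log n)^{O(1)}$. Since $w=\Theta(\log n)$, negligible terms are dominated by all other terms.

We use the chain rule for $K$ and the resulting submodularity, which hold up to $O(\log n)$ for our strings~\cite{LV08}. A tuple is \emph{incompressible} if its total length is $\lesssim$ its complexity. Every subtuple is then incompressible, even given the other entries.

\begin{lemma}\label{lem:basic}
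\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If a memory state $M$ represents the $n$ keys with names in $X$, then $(M,v_{[2n]\setminus X})$ is incompressible and $K(M\mid v_X)=O(rn)$. There are at most $2^{O(rn)}$ such states.
\item If $u$ is an incompressible tuple with $O(n)$ entries, then for every string $z$ of length $O(nw)$ and all index sets $P,P'$,
\[K(z\mid u_{P\cap P'})\lesssim K(z\mid u_P)+K(z\mid u_{P'}).\]
\item If a run of steps deletes the names $D$, inserts the names $A$, probes only cells in $S$, and takes $M$ to $M'$, then $K(M'[S]\mid M[S],v_{D\cup A})\lesssim0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Running all queries on $M$ recovers $v_X$, and $Nw\le nb+O(rn)$. This gives incompressibility. The chain rule gives $K(M\mid v_X)\le K(M)-K(v_X)+O(\log n)=O(rn)$, and the count follows.

(b) By submodularity, $K(z,u_{P\cap P'})+K(u_{P\cup P'})\lesssim K(z,u_P)+K(z,u_{P'})$. Subtract the lengths of the four subtuples of $u$.

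(c) Simulate every order of the updates on $M[S]$, and discard the runs that leave $S$. The others are true runs from $M$, and they end with the same key set. By (a) they have at most $2^{O(rn)}$ results, so an index of $O(rn)$ bits identifies $M'[S]$.
\end{proof}

\subsection{Threads}

\begin{definition}
A \emph{thread} at time $s$ is a pair $(J,C)$, where $J$ is a set of present old names and $C$ is a nonempty set of cells. For a set $\cG$ of threads, $J(\cG)$ and $C(\cG)$ denote the unions of these sets. A \emph{$(j,\eps)$-family} is a set of threads with $|J|\le j$, with pairwise disjoint sets $J$ and pairwise disjoint sets $C$, such that every subset $\cG$ satisfies
\begin{equation}\label{eq:thread}
 K\bigl(M_s[C(\cG)]\bigm| v_{J(\cG)\cup\dead(s)}\bigr)\le\bigl(|C(\cG)|-|\cG|\bigr)w+\eps nw .
\end{equation}
\end{definition}

By Lemma~\ref{lem:basic}(a), the memory is incompressible given the deleted values. Hence, for $\eps\ge1/\log\log n$,
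\begin{equation}\label{eq:empty}
 \text{a $(j,\eps)$-family has at most $2\eps n$ threads with $J=\varnothing$.}
\end{equation}

For integers $j\ge0$ and $x$, let $\Prop(j,x)$ be the following statement.
\begin{quote}
We have $x\ge x_0$ and $F_{2j+3}(x)\le\log\log n$. Moreover, at some fixed time $s\in[0,m_0-n/x]$ there is a $(j,1/F_{2j+3}(x))$-family that is determined by the past and has expected size at least $n/x$.
\end{quote}
Let $j_0=\lceil48Tn/N\rceil=O(T)$.

\begin{lemma}[Start Lemma]\label{lem:start}
If $F_{2j_0+5}(x_0)\le\log\log n$, then $\Prop(j_0,x)$ holds for some $x$.
\end{lemma}

\begin{lemma}[Step Lemma]\label{lem:step}
If $j\ge1$ and $\Prop(j,x)$ holds, then $\Prop(j-1,x')$ holds for some $x'$.
\end{lemma}

Sections~\ref{sec:step}--\ref{sec:start} prove these two lemmas. We first deduce the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
By~\eqref{eq:empty}, $\Prop(0,x)$ fails for every $x$. The two lemmas therefore give $F_{2j_0+5}(x_0)>\log\log n$. Choose $i=O(T)$ with $x_0+3\le2^{r+1+i}$. By~\eqref{eq:ack},
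\[
 n\le F_{2j_0+5}^{(3)}(x_0)\le F_{2j_0+6}(x_0+3)\le F_{2j_0+7}(r+2+i)\le F_{2j_0+7+i}(r+2).
\]
Thus $\alpha(n,r)=O(T)=O(t_u)$. The last sentence of the theorem follows because~\eqref{eq:ack} gives $\alpha(n,\alpha_k(n))\ge k-O(1)$ for $k\le\alpha(n)$.
\end{proof}

\section{Step Lemma}\label{sec:step}

Take the time $s$ and the family given by $\Prop(j,x)$, and put $\eps=1/F_{2j+3}(x)$. Discard the threads with $J=\varnothing$ and those with more than $x^2$ cells. By~\eqref{eq:empty} and disjointness, this removes at most $2\eps n+N/x^2$ threads, so at least $n/(2x)$ remain in expectation. In each remaining thread $(J,C)$, call the least name in $J$ its \emph{trigger}, and say that the cells of $C$ are \emph{attached} to the trigger.

Let $y_0$ be the power of two in $[x^3,2x^3)$. Let $W$ consist of the $\ell=\bar n/y_0$ steps after time $s$. We subdivide $W$ dyadically.

\subsection{A Potential Function}

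A step \emph{touches} the cells that it probes and the cells attached to the name that it deletes. A step touches at most $T+2N/n=O(T)$ cells in expectation. For an interval $I\subseteq W$, let $S_I$ be the set of cells touched in $I$. The \emph{transcript} $\tr(I)$ lists the contents of $S_I$ before and after $I$, and the values of the names inserted or deleted in $I$. Define
\[
 \Psi(I)=K(\tr(I))+2w|S_I|+n,\qquad
 \psi(y)=\frac1{\ell w}\,\E\sum_{I\subseteq W\text{ of scale }y}\Psi(I).
\]
If $I$ is split into $I_1,\dots,I_\lambda$, then their transcripts determine $\tr(I)$. Hence
\begin{equation}\label{eq:sub}
 \sum_i\Psi(I_i)-\Psi(I)\ \ge\ 2w\Bigl(\sum_i|S_{I_i}|-|S_I|\Bigr)\ \ge\ 0 .
\end{equation}
So $\psi$ is nondecreasing. Since $\Psi(I)\le4w|S_I|+2b|I|+O(n)$, we also have $0\le\psi\le O(T)\le x$.

The next lemma says that where $\psi$ hardly grows, each deletion has its own cells, and these cells receive almost no information from other cells or from the insertions.

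\begin{lemma}[Batch Lemma]\label{lem:batch}
There is an absolute integer constant $c_0\ge1$ with the following property. Let $I\subseteq W$ have scale $z$ and $m$ steps, where $2^{z^2}\le\log\log n$. Let $I_1,\dots,I_\lambda$ be its subintervals of scale $2^{z^2}$, and put $\Delta(I)=\sum_i\Psi(I_i)-\Psi(I)$. Suppose that $I$ deletes the names $D$ and takes the memory from $M$ to $M'$. Let $x_0/z\le\delta\le\eta<1/2$.

With probability at least $1-2^{-n}$, there are pairwise disjoint sets $C_d\subseteq S_I$ for $d\in D$, with $C_d$ containing the cells attached to $d$, such that every union $C$ of some of these sets satisfies
\begin{equation}\label{eq:batch}
 K(M'[C]\mid M[C],v_D)\lesssim
 O\Bigl(\eta^{-c_0}\bigl(\Delta(I)\log\tfrac1\delta+\delta x^2mw\bigr)+\eta x^2|S_I|w\Bigr).
\end{equation}
\end{lemma}

We prove it in Section~\ref{sec:batch}, and now finish the proof of the Step Lemma.

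\subsection{Following the Threads}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
\emph{Choosing the scales.} Write $F=F_{2j+1}$ and let $y_{i+1}=F^{(4)}(y_i)$. By~\eqref{eq:ack},
\[y_{x^3}\le F_{2j+2}(6x^3)\le F_{2j+3}(x)\le\log\log n.\]
Since $\psi\le x$, some $y=y_i$ with $i<x^3$ satisfies $\psi(F^{(4)}(y))-\psi(y)\le x^{-2}$. Set
\[
 x'=y^2,\qquad \eps'=1/F(x'),\qquad \eta=(\eps')^4,\qquad \delta=\eta^{2c_0+2}.
\]
As $y\ge x_0$ is large, $\delta^{-3}\le F^{(3)}(y)$ and $\eps\le1/F^{(4)}(y)\le\eps'/2$.

Next let $z_0=\delta^{-2}$ and $z_{i+1}=2^{z_i^2}$. Then $z_{x/\delta}\le F_3(\delta^{-3})\le F^{(4)}(y)$. So some $z=z_i$ with $i<x/\delta$ satisfies $\psi(2^{z^2})-\psi(z)\le\delta$. Call the intervals of scale $y$ \emph{rounds}, and those of scale $z$ \emph{batches}.

Apply Lemma~\ref{lem:batch} to every batch. The right sides of~\eqref{eq:batch} have expected sum
\[
 O\bigl(\eta^{-c_0}\delta(\log\tfrac1\delta+x^2)+\eta x^3\bigr)\,\ell w\le(\eps')^2\ell w .
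\]
A batch is \emph{good} if the sets $C_d$ exist and the right side of~\eqref{eq:batch} is at most $\eps'mw/4$. For a good batch we take the lexicographically first choice of these sets. The expected number of steps in other batches is at most $(2^{-n}+4\eps')\ell\le\ell/x^2$.

\medskip\noindent\emph{Counting survivors.} A thread $(J,C)$ with trigger $d$ \emph{survives} if:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $d$ is deleted in $W$, and no earlier step of $W$ probes a cell of $C$;
\item the batch that deletes $d$ is good;
\item no later batch of the same round touches a cell of $C_d$.
\end{enumerate}
Each probe meets at most one thread. So before any step of $W$, the expected number of unprobed threads whose trigger is present is at least $n/(2x)-(T+1)\ell\ge n/(4x)$. The step deletes each such trigger with probability at least $1/n$. Thus at least $\ell/(4x)$ threads satisfy (i) in expectation.

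Each step deletes at most one trigger, so (ii) removes at most $\ell/x^2$ of them in expectation. A thread removed by (iii) gives a pair of a batch and a cell that is touched in this batch and again later in the round. Different threads give different pairs. By~\eqref{eq:sub}, the expected number of such pairs is at most $\ell(\psi(z)-\psi(y))\le\ell/x^2$.

So at least $\ell/(8x)$ threads survive in expectation. Some fixed round therefore deletes the triggers of at least $\bar n/(8xy)\ge n/x'$ survivors in expectation. Let $s'$ be the end of this round; note that $s'\le s+\ell\le m_0-n/x'$. Replace each of its survivors $(J,C)$ by $(J\setminus\dead(s'),C_d)$.

\medskip\noindent\emph{Checking the new family.} It is determined by the past at time $s'$. Its name sets are disjoint and have size at most $j-1$. Its cell sets are disjoint by Lemma~\ref{lem:batch} within a batch, and by (iii) across batches.

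Let $\cG'$ be a subset of the new family, coming from the subset $\cG$ of the old one. Suppose that the values of $J(\cG')\cup\dead(s')$ are given. This set contains $J(\cG)\cup\dead(s)$ and all names deleted in the round. Describe $M_s[C(\cG)]$ by~\eqref{eq:thread}. By (i), these cells have the same contents when their batches begin. Spend $w$ bits on each other cell of $C(\cG')$, to give its contents when its batch begins. Then~\eqref{eq:batch} gives the contents after the batches, at a total cost $\lesssim\eps'nw/4$. By (iii), these are still the contents at time $s'$. The description has length
\[
 \lesssim\bigl(|C(\cG')|-|\cG'|\bigr)w+(\eps+\eps'/4)nw .
\]
Since $\eps\le\eps'/2$, we have a $(j-1,\eps')$-family, and $\Prop(j-1,x')$ holds.
\end{proof}

\section{Batch Lemma}\label{sec:batch}

The proof rests on a combinatorial statement, which we prove in Section~\ref{sec:owner}. Think of $f(Y)$ as the information that crosses the cut between $Y$ and its complement.

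\begin{lemma}[Owner Lemma]\label{lem:owner}
There is an absolute integer constant $c_0\ge1$ with the following property. Let $G$ be the disjoint union of finite sets $X_0\ne\varnothing$ and $Z_0$. Suppose that $f:2^G\to\mathbb R_{\ge0}$ satisfies, for some $\kappa,e\ge0$:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $f(Y)=f(G\setminus Y)$ and $f(Y\cup Y')\le f(Y)+f(Y')$ for all $Y,Y'$;
\item $f(Y)\le\kappa|Y|+e$ for all $Y$;
\item $\E_X\min\{f(Y):Y\cap X_0=X\}\le e$, for a uniformly random $X\subseteq X_0$.
\end{enumerate}
Then for every $\eta\in(0,1/2)$ there is a partial map $o:Z_0\to X_0$ such that
\[f\bigl(X\cup o^{-1}(X)\bigr)\le\eta^{-c_0}e+\eta\kappa|Z_0|\qquad\text{for all }X\subseteq X_0.\]
\end{lemma}

Note that (a) implies $f(Y\cap Y')\le f(Y)+f(Y')$ and $f(Y\sd Y')\le2f(Y)+2f(Y')$.

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
Let $A$ be the set of names inserted in $I$. Put $X_0=D\cup A$, and let $Z_0$ consist of the cells in $S_I$ that are not attached to a name in $D$. The \emph{cells of} a set $Y\subseteq G=X_0\cup Z_0$ are those in $Y\cap Z_0$ and those attached to names in $Y$. Let $\langle Y\rangle$ list their contents in $M$ and $M'$, and the values of the names in $Y$. Thus $\langle G\rangle=\tr(I)$. Define
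\[
 f(Y)=K\langle Y\rangle+K\langle G\setminus Y\rangle-K\langle G\rangle+\nu .
\]
For a suitable $\nu=O(n)$, this is nonnegative and satisfies (a), by submodularity. It satisfies (b) with $\kappa=O(x^2w)$ and an additive term $O(n)$. It remains to prove (c).

\medskip\noindent\emph{Many orders have the same outcome.} Condition on the past before $I$ and on $D$ and $A$. The order $\pi$ of the updates in $I$ is then uniform. Its \emph{outcome} $(M',S_I)$ takes at most $2^{O(rn)}$ values by Lemma~\ref{lem:basic}(a), and it determines $G$ and $f$. Let $\cH(\pi)$ be the set of orders that have the same outcome as $\pi$ and no larger value of $\Delta(I)$. For each outcome and each $\mu$, the orders $\pi$ with this outcome for which $\cH(\pi)$ has density below $\mu$ have total density below $\mu$. So with probability at least $1-2^{-n}$, the set $\cH(\pi)$ has density $2^{-O(rn)}$. Assume this from now on.

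An order in $\cH(\pi)$ defines a coloring $h:G\to[\lambda]$. A name gets the index of the subinterval that updates it, and a cell of $Z_0$ gets the index of the first subinterval that touches it. Let $Y$ be a union of color classes. Then $\langle Y\rangle$ can be read off from the transcripts of the corresponding subintervals, except for cells touched in several subintervals. There are at most $\sum_i|S_{I_i}|-|S_I|$ such cells, and each costs $2w$ bits. Treating $G\setminus Y$ in the same way, we get
\begin{equation}\label{eq:color}
 f(Y)\lesssim\Delta(I)\qquad\text{for every union $Y$ of color classes.}
\end{equation}

A uniform order induces a uniform coloring of $X_0$ among those that are balanced on $D$ and on $A$. These have density at least $(m+1)^{-2\lambda}\ge2^{-n}$ in $[\lambda]^{X_0}$. So the colorings of $X_0$ that arise from $\cH(\pi)$ have density $2^{-O(rn)}$ in $[\lambda]^{X_0}$.

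\medskip\noindent\emph{Every set of names extends to a small cut.} Fix $X\subseteq X_0$. Among these colorings, keep those with the most frequent restriction to $X$. They have density $2^{-O(rn)}$ in $[\lambda]^{X_0\setminus X}$. Let $h$ be one of them. The colorings that agree with $h$ on at least $\delta m$ names outside $X$ have density at most $2^{2m}\lambda^{-\delta m}$. Since $\log\lambda\ge z^2/2$ and $m\ge n/(2z)$, we have $\delta m\log\lambda\ge x_0n/4$. As $c_1$ is large, some kept coloring $h'$ agrees with $h$ on fewer than $\delta m$ names outside $X$. Extend $h$ and $h'$ to $G$ using orders in $\cH(\pi)$ that induce them.

Take $p=\lceil\log(1/\delta)\rceil$ random maps $\varphi_i:[\lambda]\to\{0,1\}$, and let
\[Y=\{g\in G:\varphi_i(h(g))=\varphi_i(h'(g))\text{ for all }i\}.\]
By (a) and~\eqref{eq:color}, $f(Y)\lesssim4p\Delta(I)$. The set $Y$ contains $X$, and for some choice of the maps it contains at most $3\delta m$ other names. Remove those names, using (a) and (b). This proves (c) with
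\[e\lesssim O\bigl(\Delta(I)\log(1/\delta)+\delta x^2mw\bigr).\]

\noindent\emph{Conclusion.} Let $o$ be given by Lemma~\ref{lem:owner}, and let $C_d$ consist of $o^{-1}(d)$ and the cells attached to $d$. For $X\subseteq D$, put $Y=X\cup o^{-1}(X)$ and $C=\bigcup_{d\in X}C_d$. By Lemma~\ref{lem:basic}(c),
\[
 K\langle G\rangle\lesssim K(M[S_I],v_{X_0})\lesssim K(M[C],v_X)+K\langle G\setminus Y\rangle .
\]
Therefore $K(M'[C]\mid M[C],v_X)\lesssim K\langle Y\rangle-K(M[C],v_X)\lesssim f(Y)$, which gives~\eqref{eq:batch}.
\end{proof}

\section{Owner Lemma}\label{sec:owner}

A \emph{dictator} is a function $2^{X_0}\to\{0,1\}$ of the form $X\mapsto\mathbf 1[d\in X]$. We use the following standard fact (see~\cite{BGS98} and \cite[Section~7.1]{OD14}). There is a nonadaptive randomized test with $O(1)$ queries that always accepts a dictator, and that rejects with probability $\Omega(1)$ any function differing from every dictator on more than a tenth of the inputs. The constants do not depend on $X_0$.

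\begin{proof}[Proof of Lemma~\ref{lem:owner}]
For any $X\subseteq X_0$ and a uniform $X'$, the set $X\sd X'$ is also uniform. Taking the symmetric difference of two sets given by (c), we obtain a set $Y(X)$ with $Y(X)\cap X_0=X$ and $f(Y(X))\le4e$. By (a) and disjunctive normal form, any Boolean combination of $p$ such sets has $f$-value at most $4p2^pe$.

For $g\in G$, define $\chi_g(X)=\mathbf 1[g\in Y(X)]$. If $g\in X_0$, this is the dictator of $g$. Repeat the test $O(\log(1/\eta))$ times, using the same coins for all the functions $\chi_g$. Fix the coins so that at most $\eta|Z_0|/4$ elements $g$ are accepted although $\chi_g$ is not within $1/10$ of a dictator. The set $V$ of accepted elements contains $X_0$. Since the test is nonadaptive, $V$ is a Boolean combination of $O(\log(1/\eta))$ sets $Y(\cdot)$. If $g\in V\cap Z_0$ and $\chi_g$ is within $1/10$ of the dictator of $d$, set $o(g)=d$.

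Now fix $X$. We use self-correction~\cite{BLR93}. Draw $O(\log(1/\eta))$ uniform sets $X_i$, and let $V'$ be the set of $g$ for which most of the bits $\chi_g(X_i)\oplus\chi_g(X_i\sd X)$ equal $1$. Then $V'\cap X_0=X$. If $o(g)$ is defined, each bit equals $\mathbf 1[o(g)\in X]$ with probability at least $4/5$. So for some choice of the $X_i$, the majority is wrong for at most $\eta|Z_0|/4$ such $g$.

Thus $X\cup o^{-1}(X)$ differs from $V\cap V'$ in at most $\eta|Z_0|/2$ elements. By (a) and (b), its $f$-value is at most $2f(V\cap V')+\eta\kappa|Z_0|+2e$. Finally $f(V\cap V')\le4p2^pe$ with $p=O(\log(1/\eta))$.
\end{proof}

\section{Start Lemma}\label{sec:start}

We first show that many cells depend on only $O(T)$ keys each. We then make these key sets disjoint.

\begin{proof}[Proof of Lemma~\ref{lem:start}]
Write $F=F_{2j_0+3}$, and let $d_0=x_0$ and $d_{i+1}=F(d_i^5)^2\le F^{(3)}(d_i)$. By~\eqref{eq:ack}, the number $d_*=d_{j_0+1}$ is at most $F_{2j_0+5}(x_0)\le\log\log n$. Set $\eta=d_*^{-2}$, $\delta=\eta^{c_0+1}$ and $a=\lfloor\delta n\rfloor$.

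Let $M=M_0$, and let $O'$ be the set of old names present at time $0$. For an $a$-subset $X\subseteq O'$, let $S(X)$ be a smallest set of cells probed by a continuation of $a$ steps that deletes exactly $X$. The true continuation deletes a uniform $X$. So by Markov's inequality, with probability at least $1/2$ over the past, we have $\E_X|S(X)|\le4Ta$ and the phase has probed at most $N/4$ cells so far. Fix such a past; for other pasts we use the empty family.

Let $\cL$ be the set of cells $c$ that the phase has not probed and that satisfy $\Pr_X[c\in S(X)]\le16Ta/N$. Then $|\cL|\ge N/2$. Apply Lemma~\ref{lem:basic}(a) to the state at the start of the phase and to the state after $X$ is deleted. Together with Lemma~\ref{lem:basic}(b), this gives
\begin{equation}\label{eq:indep}
 K(M[\cL]\mid v_O)\lesssim0,\qquad K(M[\cL\setminus S(X)]\mid v_{O\setminus X})\lesssim0 .
\end{equation}

Consider the graph on the $a$-subsets of $O'$ in which disjoint sets are adjacent. Its nontrivial normalized eigenvalues have absolute value at most $a/(|O'|-a)=O(\delta)$~\cite{Lov79}. So a vertex set of density $p$ contains both ends of a random edge with probability at most $p^2+O(\delta p)$. For random disjoint $X,X'$, it follows that
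\begin{equation}\label{eq:kneser}
 \E|\cL\cap S(X)\cap S(X')|=O(T^2\delta^2n).
\end{equation}

\noindent\emph{Finding the keys of each cell.} Partition $O'$ at random into \emph{packets} of size $2a$, leaving fewer than $2a$ names over. Split each packet $D$ at random into halves $X_1,X_2$, and put $Z_D=\cL\cap(S(X_1)\cup S(X_2))$. By~\eqref{eq:indep} and Lemma~\ref{lem:basic}(b), $K(M[\cL\setminus Z_D]\mid v_{O\setminus D})\lesssim0$. For $Y\subseteq G=D\cup Z_D$, define
\[
 \phi(Y)=K\bigl(M[Y\cap Z_D]\bigm|v_{(O\setminus D)\cup(Y\cap D)}\bigr),\qquad f(Y)=\phi(Y)+\phi(G\setminus Y)+\nu,
\]
with a suitable negligible $\nu$. We check the hypotheses of Lemma~\ref{lem:owner} for $X_0=D$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Up to negligible terms, $\phi$ is clearly subadditive under unions. It is subadditive under intersections by Lemma~\ref{lem:basic}(b).
\item We have $\phi(Y)\lesssim w|Y|$, and $\phi(G\setminus Y)\lesssim b|Y|$ by~\eqref{eq:indep}. So $\kappa=O(w)$.
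\item For an $a$-subset $X\subseteq D$, take $Y=X\cup(Z_D\cap S(X))$. By~\eqref{eq:indep}, $f(Y)\lesssim w|\cL\cap S(X)\cap S(D\setminus X)|$. A uniform subset of $D$ can be coupled with a uniform $a$-subset at expected distance $O(\sqrt n)$, which has a negligible effect. So (c) holds with some $e_D$, and $\E e_D=O(T^2\delta^2nw)$ by~\eqref{eq:kneser}.
\end{enumerate}
Fix the packets so that $\sum_D|Z_D|\le12Tn$ and $\sum_De_D=O(T^2\delta nw)$. Let $o_D$ be the maps given by Lemma~\ref{lem:owner}. For $c\in\cL$, let $J(c)$ be the set of all names $o_D(c)$ that are defined.

Take any $C\subseteq\cL$, and put $J(C)=\bigcup_{c\in C}J(c)$ and $X_D=D\setminus J(C)$. Since $C$ avoids $o_D^{-1}(X_D)$, we have $K(M[C]\mid v_{O\setminus X_D})\lesssim f(X_D\cup o_D^{-1}(X_D))$. Combine these bounds over all packets by Lemma~\ref{lem:basic}(b), and pay $2ab$ bits for the leftover names. We obtain
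\begin{equation}\label{eq:junta}
 K\bigl(M[C]\bigm|v_{J(C)\cup\dead(0)}\bigr)\le O(\eta^{-c_0}T^2\delta+\eta T+\delta)\,nw\le nw/d_* .
\end{equation}

\noindent\emph{Making the key sets disjoint.} As $\sum_c|J(c)|\le12Tn$, at least $N/4$ cells of $\cL$ have $|J(c)|\le j_0$. Keep only these. The \emph{degree} of a name is the number of kept cells $c$ for which $J(c)$ contains it. For each $c$, one of the $j_0+1$ ranges $(d_i,d_{i+1}]$ contains no degree of a name in $J(c)$. Choose an $i$ that works for at least $N/(4(j_0+1))$ cells, and keep only those.

At most $j_0N/d_{i+1}$ names have degree above $d_{i+1}$. Remove them from all sets $J(c)$. This raises the right side of~\eqref{eq:junta} to $O(j_0nw/d_{i+1})\le nw/F(d_i^5)$. Each set $J(c)$ now meets at most $j_0d_i$ others, so a greedy choice gives $\Omega(n/(j_0^2d_i))$ cells with disjoint sets. The pairs $(J(c),\{c\})$ form a $(j_0,1/F(d_i^5))$-family.

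The index $i$ depends on the past, but some fixed $i$ occurs with probability at least $1/(2j_0+2)$. Use the empty family when it does not. The expected size is $\Omega(n/(j_0^3d_i))\ge n/d_i^5$, so $\Prop(j_0,d_i^5)$ holds.
\end{proof}

\section{Lower Bound with Slow Queries}\label{sec:slow}

We keep the setting of Section~\ref{sec:hard}. As in~\cite{LLYZ23}, we compare two runs that insert different keys in a segment but reach the same final state. Here we do not execute the queries. We only require the two runs to probe the same cells among those that the queries would read, so the query time affects only the choice of scales.

\begin{lemma}\label{lem:slow}
Let $I\subseteq(0,m_0]$ be an interval with $m$ steps and scale $z\ge c_1(T+r+q)$, where $2^{z^2}\le\log\log n$. Split it into $\lambda$ segments of scale $2^{z^2}$. Let $\beta_i$ be the number of cells probed both in segment $i$ and in a later segment. Then $\sum_i\E\beta_i=\Omega(m)$.
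\end{lemma}
\begin{proof}
Let $m'=m/\lambda$. Segment $i$ deletes the names $D_i$, inserts the names $A_i$, and probes the cells $S_i$. Put $D=\bigcup_iD_i$ and $A=\bigcup_iA_i$, and let $M'$ be the state after $I$. Let $Q_i$ be the set of cells that the queries for the keys of $D_i$ would read just before segment $i$. Then $\E|Q_i|\le8qm'$.

Fix $i\le\lambda/2$. Let $\Pi_i$ consist of $D$, $A$, $D_i$ and the past before segment $i$; it determines $Q_i$. Let $Z_i=(M',S_i\cap Q_i)$. Sample two runs that are independent given $(\Pi_i,Z_i)$, and mark them with superscripts $1$ and $2$. Put $g_i=|A_i^1\cap A_i^2|$.

\medskip\noindent\emph{The two runs insert mostly different keys.} Write $H$ for Shannon entropy. We have $H(A_i\mid\Pi_i)\ge\log\binom{m/2}{m'}\ge m'\log\lambda-m'$. On the other hand, $\log\binom mu\le u\log\lambda+O(m')$ for $u\le m'$, so
\[
 H(A_i\mid\Pi_i,Z_i)\le H(A_i^1\mid A,A_i^2)\le(m'-\E g_i)\log\lambda+O(m').
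\]
Hence $\E g_i\cdot\log\lambda\le\mathrm I(A_i;M'\mid\Pi_i)+\E|Q_i|+O(m')$. By the chain rule and Lemma~\ref{lem:basic}(a), the mutual information terms sum to $O(rn)=O(rzm)$. Since $\log\lambda\ge z^2/2$, we get $\sum_{i\le\lambda/2}\E g_i\le m/4$.

\medskip\noindent\emph{Different insertions force repeated probes.} Let $M$ be the common state before segment $i$, and let $M^1,M^2$ be the states after it. Put $P^1=S_i^1\cup Q_i$, $P^2=S_i^2\cup Q_i$ and $P=P^1\cap P^2$. Each cell of $P$ is probed in segment $i$ by both runs or by neither. Remove from $P$ the cells counted by $\beta_i^1$ or $\beta_i^2$, and call the rest $P^-$. The runs have the same final state, so $M^1[P^-]=M^2[P^-]$.

The values $v_{D_i}$ can be computed from $M[Q_i]$: for each name, try all values until a query stays inside $Q_i$ and answers yes. So by Lemma~\ref{lem:basic}(c), the string $\zeta=(M^1[P^-],v_{D_i})$ has negligible complexity given $(M[P^1],v_{A_i^1})$, and also given $(M[P^2],v_{A_i^2})$. By Lemma~\ref{lem:basic}(a) and (b), $K(\zeta)\lesssim|P|w+g_ib$. But Lemma~\ref{lem:basic}(a) for $M^1$ gives $K(\zeta)\gtrsim|P^-|w+m'b$. Therefore
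\[(m'-g_i)b\lesssim(\beta_i^1+\beta_i^2)w.\]
Take expectations and sum over $i\le\lambda/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let $z_0$ be the least power of two that is at least $c_1(T+r+q)$, and let $z_{i+1}=2^{z_i^2}$. The bound is trivial if $z_0>\log\log n$. Otherwise let $W$ consist of the first $\bar n/z_0$ steps after time $0$. Let $\sigma_i$ be the expected sum, over the subintervals of $W$ of scale $z_i$, of the number of distinct cells that they probe. Then $0\le\sigma_i\le T|W|$. Lemma~\ref{lem:slow} gives $\sigma_{i+1}-\sigma_i=\Omega(|W|)$ whenever $z_{i+1}\le\log\log n$.

Since $4z_{i+1}^2\le2^{4z_i^2}$, there are at least $\log^*n-\log^*z_0-O(1)$ such indices. Also $\log^*z_0\le\log^*(r+q)+O(T)$. Hence $\log^*n-\log^*(r+q)=O(T)$.
\end{proof}

\section{Matching Upper Bound}\label{sec:ub}

The notation of this section is independent of the previous ones. The core of the construction is a \emph{block}. A block holds exactly $B$ \emph{items}, with distinct names of $\lceil10\log B\rceil$ bits and values of $b$ bits. A \emph{step} deletes one item and inserts another, given the names and values of both. The memory consists of $B$ \emph{slots} of $b$ bits and a \emph{header}. Access to the header and to the current set of names is free.

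\begin{lemma}[Block Lemma]\label{lem:block}
Let $k\ge2$ and $r\ge1$ be integers with $\alpha_k(B)\le r+2$. There is a block with a header of $O(rB)$ bits, using private coins, whose memory and name set always determine all values. Any fixed sequence of $m$ steps makes $O(km+B)$ slot accesses in expectation.
\end{lemma}

\subsection{From Blocks to Dictionaries}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
We may assume $r\le\log\log n$. Store the size of the set, and pad the set to exactly $n$ keys with the dummy keys $U+1,U+2,\dots$. Every update then replaces one known key by another. Apply a shared random permutation of $\{0,1\}^{a_0}$ to the keys, where $a_0=\lceil\log(U+n)\rceil$. Let $q'$ be the larger of $\min\{q,\sqrt{\log n}\}$ and a large constant.

\medskip\noindent\emph{The tree.} A node at depth $j$ holds exactly $B_j$ keys with a known prefix, and stores their remaining $a_j$ bits. The root has $B_0=n$. If $B_j>q'$, choose a power of two $g_j$ with $\mu=B_j/g_j\in[\log^6B_j,2\log^6B_j)$. The next $\log g_j$ bits split the keys into $g_j$ buckets. Each bucket passes exactly $B_{j+1}=\lfloor\mu-\mu^{2/3}\rfloor$ keys to a child, with $a_{j+1}=a_j-\log g_j$. The other $O(B_j/\log^2B_j)$ keys stay in a chained hash table, with a doubly linked list for each bucket. This takes $a_j+O(\log B_j)$ bits per key.

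If $B_j\le q'$, the node is a block with $k=\max\{2,\alpha(n,r)\}$. The first $\lceil10\log B_j\rceil$ of the $a_j=\Omega(\log n)$ bits form the name, and the rest form the value. We store the name set optimally. It fits in $O(1)$ words together with the header. The depth of the tree is $O(d)$.

A node is \emph{irregular} if some bucket has fewer than $B_{j+1}$ keys or, for a block, if two names coincide. An irregular node stores only a flag and an optimal encoding of its key set. An operation that finds or leaves a node irregular reads all of it, and an update rebuilds it, in $O(B_j)$ probes.

A replacement at an internal node adds the new key to the table. If the old key is in the table, we remove it. Otherwise we take the first key from the list of its bucket, and let it replace the old key in the child. If that list is empty, the node has become irregular. A query searches the tables on its path and then reads its whole block.

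\medskip\noindent\emph{Time.} In rebuilds, order the keys by their unpermuted values. Then the keys held at depth $j$, and the operations that reach this depth, depend on the permutation only through the first $a_0-a_j$ bits of its outputs. Given these bits, the suffixes in a node form a uniform $B_j$-set. By a Chernoff bound for internal nodes and a union bound for blocks, the node is irregular at a given time with probability $O(B_j^{-2})$. So each internal node on the path costs $O(1)$ expected probes. The operations on a block are independent of its private coins, and the additive $O(B)$ in Lemma~\ref{lem:block} is charged to the rebuild that created the block. The time bounds follow.

\medskip\noindent\emph{Space.} Give a node at depth $j$ a region of $B_j(a_j-\log B_j+\omega_j)$ bits. Any $\omega_j\ge3$ suffices for an irregular node, and $\omega_j=O(r)$ suffices for a block. For an internal node, $g_jB_{j+1}=B_j(1-O(1/\log^2B_j))$, so $\omega_j=\omega_{j+1}+O(1/\log B_j)$ suffices. These increments sum to $O(1)$. The root therefore takes $\log\binom Un+O(rn)$ bits.
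\end{proof}

\subsection{The Block Structure}

Let $t=\Theta(k)$ be a power of two that is at least a large constant times $k$. Let $\bar B$ be the largest power of two not exceeding $B$.

If $2^{rt}\ge B^{1/100}$, a simple solution works. Sort the values by name every $\lceil B/t\rceil$ steps. In between, put each new value in the slot just vacated, and record this slot in the header. That takes $O(B+(B/t)\log B)=O(rB)$ bits. So assume $2^{rt}<B^{1/100}$.

We work in \emph{epochs} of $\bar B/t$ steps, and rebuild the block at the start of each. Set
\[\tau_1=2^{-rt},\qquad\tau_{\ell+1}=\tau_\ell^4,\]
and let $L\ge2$ be the first index with $\tau_L\le B^{-1/100}$. Then $\tau_L>B^{-1/25}$. For $1\le\ell\le L$, cut the epoch into $1/(t\tau_\ell)$ \emph{$\ell$-periods} of $\tau_\ell\bar B$ steps. A boundary between two periods is a \emph{tick}. Its \emph{rank} is the least $\ell$ for which it separates two $\ell$-periods.

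Each slot holds the XOR of some values. We view the memory as a matrix over $\mathbb F_2$, with a row for each slot and a column for each present item. A set of slots \emph{determines} an item if its rows span the unit vector of that item.

\paragraph{References and guests.}
At the start of an epoch, choose disjoint uniformly random sets of $p_\ell=\lceil\tau_\ell^2B\rceil$ items, for $1\le\ell<L$. These are the \emph{references} of level $\ell$. Match them, in order of name, to $p_\ell$ fixed slots, the \emph{homes} of level $\ell$.

Every other item, including every item inserted later, is a \emph{guest}. A guest occurs in exactly one slot and has a level in $\{0,\dots,L\}$. Initially all guests have level $0$ and are matched in order to the non-home slots.

\paragraph{Where references occur.}
For each slot $c$ and level $\ell<L$, draw an independent random ordering of the homes of level $\ell$. Let $\Gamma_\ell(c)$ consist of the first $t$ references in this ordering that were present at the start of the current $\ell$-period (all of them, if fewer remain). The deletion of a member of $\Gamma_\ell(c)$ is a \emph{loss} of $(c,\ell)$. Losses are counted anew in each $\ell$-period.

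Each pair $(c,\ell)$ has a \emph{backup level} $\beta_\ell(c)\in(\ell,L]$. Let $\Lambda_j=\{F_j(0),F_j(1),\dots\}$ for $j\ge2$, and let $\Lambda_j$ be the set of all positive integers for $j\le1$. Every $\ell$-period starts with $\beta_\ell(c)=L$. At a tick of rank $e>\ell$, if $(c,\ell)$ has had $i\ge2$ losses, we set
\begin{equation}\label{eq:rule}
 \beta_\ell(c)\leftarrow\min\bigl\{\beta_\ell(c),\ \min\{e'\in\Lambda_{k+2-i}:e'\ge e\}\bigr\}.
\end{equation}
The \emph{active levels} of $c$ form a chain. The first is $\ell$ if $c$ is a home of level $\ell$, and $1$ otherwise. If $\ell$ is active and $\beta_\ell(c)<L$, then $\beta_\ell(c)$ is the next. A tick of rank $e$ does not change which levels below $e$ are active.

The row of $c$ contains the present members of $\Gamma_\ell(c)$ for each active level $\ell$. In addition, a home may have the entry of its own reference flipped. At the start of each $\ell$-period, we choose these flips to make one square submatrix nonsingular: the one formed by the present references of level $\ell$ and their homes. This is possible by making the leading principal minors nonzero one at a time.

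\paragraph{Read sets.}
Let $\cR_1$ be the set of slots without a guest of level $0$. For $2\le\ell\le L$, call $Y\subseteq\cR_1$ \emph{$\ell$-stopping} if no reference of level below $\ell$ occurs in exactly one slot of $Y$. These are the stopping sets of coding theory~\cite{DPT02}, and they are closed under unions. Let $\cR_\ell$ be the union of all $\ell$-stopping sets of size at most $\tau_\ell B/2$, and let $\cR_{L+1}=\varnothing$.

Then $\cR_1\supseteq\cR_2\supseteq\cdots$, and $\cR_\ell$ contains all homes of level at least $\ell$. Within an $\ell$-period, $\cR_1$ only grows and the columns of references of level below $\ell$ only disappear, so $\cR_\ell$ only grows. We maintain two invariants.
\begin{enumerate}[label=(I\arabic*),itemsep=0pt]
\item Every item of level $\ell\ge1$ is determined by $\cR_\ell$.
\item A guest in a home of level $\ell$ has level at least $\ell$.
\end{enumerate}
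Each slot will hold at most one guest. So by (I1), the memory also determines the guests of level $0$. Both invariants hold initially, because the matrix of references and homes is block triangular with nonsingular diagonal blocks.

\paragraph{Deletion.}
XOR the given value out of all slots in which the item occurs. Removing a column preserves the invariants.

\paragraph{Placing a guest.}
When an item is to be placed, there are more rows than columns. Let $Y$ be the lexicographically first nonempty set of rows with sum zero. No slot of $Y$ has a guest, and $Y$ is $\ell$-stopping for every $\ell$. Let $\ell$ be the largest index with $Y\subseteq\cR_\ell$.

Each pair of a name and a level has a \emph{list} of independent uniform slots. Give the item level $\ell$, and XOR it into the first slot of its list that lies in $Y\setminus\cR_{\ell+1}$. The rows of $Y$ now sum to the unit vector of the new item. So $\cR_1,\dots,\cR_\ell$ determine it, and hence still determine what they did before. The rows of $\cR_{\ell+1}$ have not changed. Both invariants are preserved.

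\paragraph{A tick of rank $e$.}
Read $\cR_e$ and decode all items of level at least $e$. XOR out the guests among them. Update the sets $\Gamma$, the backup levels and the flips, and rewrite the affected slots. This changes only columns of references of level at least $e$, whose values we know.

By (I2), the homes of level at least $e$ now have no guests. By block triangularity, for each $\ell\ge e$ the homes of level at least $\ell$ determine the references of level at least $\ell$. Next consider an item of level $\ell$ with $1\le\ell<e$. The rows of $\cR_\ell$ that summed to its unit vector now do so up to references of level at least $e$, and $\cR_\ell$ determines those. So (I1) holds.

If $e=1$, fill all non-home slots of $\cR_1$ with removed guests, matched in order, and give these guests level $0$. There are enough of them, since there are no more references than homes. Finally, for any $e$, place the remaining removed guests one by one as above.

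\subsection{Bounding the Read Sets}

Fix the steps of an epoch. An $e$-period deletes at most $\tau_ep_\ell$ references of level $\ell$ in expectation, and $\tau_ep_\ell\ge B^{22/25}$. By Chernoff bounds for sampling without replacement, the following holds with probability at least $0.99$: for all $\ell<L$ and $e\le L$, every $e$-period deletes at most $2\tau_ep_\ell$ references of level $\ell$, and at least $p_\ell/2$ of them outlast the epoch. Fix such a choice of references.

In each $\ell$-period, $\Gamma_\ell(c)$ is a random $t$-tuple of distinct references from a set of size at least $p_\ell/2$. So for any $i$ positions in this tuple, and any periods of levels $e_1,\dots,e_i$,
\begin{equation}\label{eq:loss}
 \Pr[\text{these members are deleted in these periods, respectively}]\le\prod_{j\le i}5\tau_{e_j}.
\end{equation}

\begin{claim}\label{clm:read}
With probability at least $0.98$, throughout the epoch $|\cR_1|\le2\tau_1B$ and $|\cR_\ell|\le\tau_\ell^{3/2}B$ for $2\le\ell\le L$.
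\end{claim}
\begin{proof}
The set $\cR_1$ consists of the homes and of slots vacated in the current $1$-period, which gives the first bound. For the others we use unique-neighbor expansion, as for expander codes~\cite{SS96}.

\medskip\noindent\emph{Expansion.} Fix $e<L$, an $e$-period, and a set of $u=\rho B$ slots with $\rho\le\tau_e^4$. Reveal the $tu$ members of their sets $\Gamma_e(c)$ one by one. Each repeats an earlier one with probability at most $4tu/p_e\le4t\sqrt\rho$. More than $tu/10$ repeats occur with probability at most $(2^{12}t\sqrt\rho)^{tu/10}\le\rho^{tu/40}$. There are at most $(3/\rho)^u$ sets of $u$ slots, so some such set has this many repeats with probability at most $\rho^{4u}\le B^{-4}$. Take a union bound over all $u$, $e$ and periods. With probability at least $0.99$, for any $u\le\tau_{e+1}B$ slots, at least $0.8tu$ references lie in exactly one of their sets $\Gamma_e(c)$.

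\medskip\noindent\emph{Exceptional slots.} For $2\le\ell\le L$, let $E_\ell$ contain the homes of level at least $\ell$. Let it also contain each slot $c$ for which some pair $(c,e)$ with $e<\ell$ has $30$ losses within one $(\ell-1)$-period. By~\eqref{eq:loss}, a slot has the latter property with probability at most $\ell\tau_{\ell-1}^{-1}(5t\tau_{\ell-1})^{30}\le\tau_\ell^3$. By Markov's inequality, with probability at least $0.99$ we have $|E_\ell|\le4\tau_\ell^2B$ for all $\ell$.

Call a pair \emph{weak} if it currently has more than $t/10\ge k+30$ losses. Suppose that $e$ is the last active level of $c$ below $\ell$, so that $\beta_e(c)\ge\ell$. By~\eqref{eq:rule}, $(c,e)$ had at most $k$ losses when the current $(\ell-1)$-period began. Hence, if $(c,e)$ is weak, then $c\in E_\ell$.

\medskip\noindent\emph{Small stopping sets are very small.} Let $Y$ be $\ell$-stopping with $|Y|\le\tau_\ell B$. For $e<\ell$, let $Y_e$ be the set of $c\in Y$ for which $e$ is active. Let $W_e$ be the set of $c\in Y_e$ for which $(c,e)$ is weak. A reference that lies in exactly one set $\Gamma_e(c)$ with $c\in Y_e$ must be deleted or have its home in $Y_e$. Therefore
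\[0.8t|Y_e|\le0.1t|Y_e|+0.9t|W_e|+|Y_e|,\]
and so $|Y_e|\le2|W_e|$.

Let $V_e=(Y\cap E_\ell)\cup Y_e\cup\dots\cup Y_{\ell-1}$, with $V_\ell=Y\cap E_\ell$. The observation about weak pairs gives $W_e\subseteq V_{e+1}$. Hence $|V_e|\le|V_{e+1}|+|Y_e\setminus W_e|\le2|V_{e+1}|$. Since $V_1=Y$, we get $|Y|\le2^\ell|E_\ell|\le\tau_\ell^{3/2}B$.

Now form $\cR_\ell$ by adding its stopping sets one at a time. By induction, each partial union is $\ell$-stopping and has size at most $\tau_\ell^{3/2}B+\tau_\ell B/2\le\tau_\ell B$. Its size is therefore at most $\tau_\ell^{3/2}B$.
\end{proof}

\subsection{Bounding the Time and the Header}

The Ackermann recursion enters through the number of changes of backup levels.

\begin{claim}\label{clm:backup}
In an epoch, rule~\eqref{eq:rule} makes $O(B)$ changes in expectation, and the expected number of losses at active levels is $O(B)$. The largest number of bits needed at any time to store all backup levels is also $O(B)$ in expectation.
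\end{claim}
\begin{proof}
Let $e\ge1$, and let $e^+$ be the least element of $\Lambda_j$ above $e$. Then $\Lambda_{j-1}$ has at most $2e$ elements below $e^+$. For $j\le2$ this holds because $e^+\le2e$. For $j\ge3$ it holds because $e^+=F_{j-1}(F_j(x))$ for some $x$ with $F_j(x)\le e$.

Consider the $i$-th loss of $(c,\ell)$ in an $\ell$-period, where $i\ge2$. Let $e\ge\ell$ be the largest level for which this loss and the previous one lie in the same $e$-period. Until the next loss, every change lowers $\beta_\ell(c)$ to an element of $\Lambda_{k+2-i}$. We show that only the first $2e+r+2$ elements can be used.
\begin{itemize}[itemsep=0pt]
\item If $i=2$, there are $\alpha_k(L)\le r+2$ elements below $L$.
\item If $e=L$, there are fewer than $e$ elements below $L$.
\item Otherwise a tick of rank $e+1$ lies between the two losses. After it, $\beta_\ell(c)$ is at most the least element of $\Lambda_{k+3-i}$ above $e$, and the first paragraph applies.
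\end{itemize}
Give this loss the weight $2e+r+2+t$. We store a backup level below $L$ by writing, in unary, the level $\ell$, the number $i$ of losses when it was set, and its position in $\Lambda_{k+2-i}$. Then the number of changes and the number of bits are both $O(B+\text{total weight})$. By~\eqref{eq:loss}, the expected total weight for one slot is at most
\[
 \sum_{\ell}\frac1{t\tau_\ell}\sum_{e\ge\ell}t^2\cdot5\tau_\ell\cdot5\tau_e\cdot(2e+r+2+t)=O(1),
\]
because $\tau_1=2^{-rt}$.

It remains to count losses at active levels. At any time, a slot has at most $1+\sum_\ell5t\tau_\ell=O(1)$ active levels in expectation. Whether $\ell$ is active for $c$ does not change within an $\ell$-period. It depends only on the orderings of lower levels, so it is independent of the losses of $(c,\ell)$. These have expectation at most $5t\tau_\ell$ per $\ell$-period, which is $5t/\bar B$ per step. Summing over the $\bar B/t$ steps gives $O(1)$ per slot.
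\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
By Markov's inequality, the bounds of Claims~\ref{clm:read} and~\ref{clm:backup} all hold with probability at least $0.9$, for suitable constants. This event does not depend on the lists. Assume that it occurs.

\medskip\noindent\emph{Accesses.} By (I1), at most $|\cR_e|$ items have level at least $e$. So a tick of rank $e$ spends $O(|\cR_e|)$ accesses on reading, on homes and on guests. Over the epoch, this sums to
\[O\Bigl(\frac Bt\Bigl(1+\sum_{e\ge2}\tau_e^{1/2}\Bigr)\Bigr)=O(B/t).\]
Any other slot rewritten at a tick has had a backup level lowered or reset, or a loss at an active level in a period that just ended. A reset is charged to an earlier lowering. A step costs $O(1)$ plus the number of losses that it causes at active levels. The epoch therefore makes $O(B)$ accesses.

\medskip\noindent\emph{Header.} We store the step number, the backup levels, and the kind and unary level of each name. For each home we store its flip, whether its reference is present, and whether it was present at the start of the current period of its level. This takes $O(B)$ bits. Given the random choices, it determines all columns of references.

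For each guest of level $0$, and for its slot, we store the number of the rank-$1$ tick at which they were matched, using $0$ for the start of the epoch. The matchings preserve order, so this determines them. Each nonzero number belongs to a slot vacated by a deletion. This takes $O(B+(B/t)\log(1/\tau_1))=O(rB)$ bits.

For each guest of level $\ell\ge1$, we store the position of its slot in its list. Consider a placement at level $\ell$. If $\ell<L$, then $Y\not\subseteq\cR_{\ell+1}$ implies $|Y|>\tau_{\ell+1}B/2$, so $|Y\setminus\cR_{\ell+1}|\ge\tau_{\ell+1}B/4$. If $\ell=L$, then $|Y|\ge1\ge\tau_L^{100}B$. In both cases the placement inspects at most $\tau_\ell^{-100}$ previously unseen list entries in expectation. There are $O(B/t)\le B$ placements. So with probability at least $0.99$, for every $\ell$, at most $\tau_\ell^{-101}B$ list entries of level $\ell$ are ever inspected. The stored positions at level $\ell$ are then at most $2\tau_\ell B$ positive integers with at most this sum. They can be encoded in $O(B\tau_\ell\log(1/\tau_\ell))$ bits, which sums to $O(B)$.

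\medskip\noindent\emph{Seeds and failures.} The matrix and the accesses depend only on the names and the random choices. We have shown that for each initial name set and each sequence of names, the epoch stays within its budgets for the header and the accesses with probability at least $3/4$. There are $2^{O(B\log B)}$ such inputs. By a Chernoff bound, as in Newman's theorem~\cite{New91}, there is a fixed collection of $O(B\log B)$ outcomes of the random choices such that for each input at least half of them succeed. Each epoch picks one with private coins and stores its index, together with a counter of accesses.

If the next step and its tick would exceed a budget, we instead decode everything, apply the step, and start a new epoch. The invariants hold for all random choices, so this is always possible. Every epoch makes $O(B)$ accesses. Given the past, it lasts its full $\bar B/t$ steps with probability at least $1/2$. Hence $m$ steps make $O(tm+B)=O(km+B)$ accesses in expectation.
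\end{proof}

\section{Discussions}\label{sec:discuss}

Theorem~\ref{thm:main} settles the trade-off for polynomial universes and at least one wasted bit per key. We close with what it does not cover.

\paragraph{Sublinear redundancy and small universes.}
For $r<1$, Theorem~\ref{thm:lb} still gives update time $\Omega(\alpha(n))$. Our construction stores $\Omega(n)$ bits of history, so it does not reach this range. We do not know the optimal update time there when queries are unrestricted. Our lower bounds also use $\log(U/n)=\Omega(w)$, so they do not address $U=n^{1+o(1)}$.

\paragraph{The model of the upper bound.}
Theorem~\ref{thm:ub} is an expected amortized bound in the cell-probe model. It uses free computation and a shared random permutation, and we have not given a word RAM implementation. It also uses the promise, which is part of the problem in~\cite{LLYZ23}, that only present keys are deleted and only absent keys are inserted. Without that promise, our dictionary would have to run a query before each update.

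\end{document}
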